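\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=24truemm]{geometry}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{definition}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\scrO}{\mathscr{O}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\pit}{\pi_1^{\mathrm{t}}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\dv}{\operatorname{div}}

\title[Tame fundamental groups of superelliptic curves]{Reconstruction of superelliptic curves\\ from their tame fundamental groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Tamagawa conjectured that the geometric tame fundamental group of a hyperbolic curve in characteristic $p$ determines its point in the moduli space over $\F_p$. We prove this for the once-punctured curves $y^m=f(x)$ over arbitrary algebraically closed fields, where $m$ is a prime not dividing $p(p-1)$ and $f$ is separable of degree prime to $m$ and greater than $\max(m,4)$. We also prove that surjections of tame fundamental groups of curves of the same type preserve the once-punctured hyperelliptic and superelliptic loci. Both results rest on the reconstruction, for affine curves of any type, of pencils having three reduced fibres made of cusps.
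\end{abstract}

\maketitle

\section{Introduction}

Let $U$ be a hyperbolic curve of type $(g,n)$ over an algebraically closed field of characteristic $p>0$. The prime-to-$p$ quotient of its tame fundamental group $\pit(U)$ depends only on $(g,n)$, but the whole group varies with $U$ (cf.\ \cite{Ra02}\cite{PS03}\cite{Ta04}). Otabe \cite{Ot} proved a parallel non-constancy theorem for the tame fundamental group scheme, and recovered the type and the $p$-rank from it. Behind these results is the question whether the curve itself can be recovered.

Let $U_1,U_2$ be hyperbolic curves of type $(g,n)$, and let $q_1,q_2$ be the points they define in the coarse moduli space $M_{g,[n],\F_p}$. Tamagawa's \textit{weak Isom-version conjecture} says that $\pit(U_1)\simeq\pit(U_2)$ if and only if $q_1=q_2$. The \textit{weak Hom-version conjecture} says that a surjection $\pit(U_1)\twoheadrightarrow\pit(U_2)$ exists if and only if $q_2$ is a specialization of $q_1$ (cf.\ \cite[\S1.2]{HYZ}). The cases established in the literature are those of closed points in genus $0$ and of the types $(0,4)$ and $(1,1)$ (cf.\ \cite{Ta03}\cite{HYZ}\cite{Sa20}\cite{Ya}). In the present paper, we treat loci of arbitrarily large dimension and genus, with one puncture, at all their points, closed or not.

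Fix a prime $m\neq p$ and an integer $d>\max(m,4)$ prime to $m$, and put $g=(m-1)(d-1)/2$. We call an affine curve \textit{$(m,d)$-superelliptic} if it has an equation
\[
y^m=f(x)
\]
with $f$ separable of degree $d$. Such a curve has type $(g,1)$, and these curves depend on $d-2$ moduli. Our main result is the following.

\begin{thm}(cf.\ \S\ref{sec:end})\label{thm:isom}
Assume that $p\not\equiv1\pmod m$. Let $K_1,K_2$ be algebraically closed fields of characteristic $p$. Let $U_1$ be an $(m,d)$-superelliptic curve over $K_1$ and $U_2$ any smooth connected curve over $K_2$. Then $\pit(U_1)\simeq\pit(U_2)$ if and only if $U_2$ has type $(g,1)$ and defines the same point of $M_{g,1,\F_p}$ as $U_1$.
\end{thm}

The second result needs no congruence condition, so it includes hyperelliptic curves in odd characteristic.

\begin{thm}(cf.\ \S\ref{sec:recog})\label{thm:hom}
Let $U_1$ be $(m,d)$-superelliptic and let $U_2$ be of type $(g,1)$, over algebraically closed fields of characteristic $p$. If there is a surjection $\pit(U_1)\twoheadrightarrow\pit(U_2)$, then $U_2$ is $(m,d)$-superelliptic. In particular, the weak Hom-version conjecture holds when $q_1$ is the generic point of the $(m,d)$-superelliptic locus.
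\end{thm}

The key to both is a statement about arbitrary affine curves. Recall that a surjection between the tame fundamental groups of curves of the same type identifies their sets of cusps (cf.\ Proposition \ref{prop:inertia}).

\begin{thm}(cf.\ Theorem \ref{thm:pencil})\label{thm:key}
Let $U_i\subset X_i$ ($i=1,2$) be affine hyperbolic curves of the same type with their smooth compactifications, and let $\pit(U_1)\twoheadrightarrow\pit(U_2)$ be a surjection. If three disjoint sets of cusps are reduced fibres of a morphism $X_1\to\PP^1$, then the corresponding sets are reduced fibres of a morphism $X_2\to\PP^1$.
\end{thm}

Let us describe the two ideas of the proof. The first concerns a ramified cyclic covering $Y\to Z$. Unequal dimensions of eigenspaces force the Hasse--Witt invariant of a representation pulled back from $Z$ to be non-maximal. We show that this degeneracy survives twisting by the Kummer character of a unit. On the other hand, after twisting by a character whose line bundle is not Galois invariant, it disappears for a general representation of large rank. This detects linear equivalences between divisors supported on the cusps, and gives Theorem \ref{thm:key}.

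The second idea recovers the positions of the cuspidal fibres. We encode any polynomial in these positions as the determinant of the Hasse--Witt matrix of a character $\chi$ on a Kummer covering of the line. The group $\pit(U)$ does not directly give the invariant of $\chi$, but only its sum with $m-1$ others over which we have no control. If $p\not\equiv1\pmod m$, Frobenius permutes these other terms freely, and a congruence isolates the one we need.

\begin{rem}
\begin{enumerate}
\item Reading coordinates from generalized Hasse--Witt invariants is Tamagawa's method \cite{Ta03}; he used linear relations over $\overline{\F}_p$. The obstruction from unequal eigenspaces is the one studied by Bouw \cite{Bo01}, and the bundle $B$ is Raynaud's \cite{Ra82}. Hrushovski's theorem was used to produce Frobenius-periodic bundles in \cite{DM10}\cite{EM10}. Raising the gonality by cyclic coverings of large prime degree is an idea from \cite{Ta04}.
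\item We do not prove either conjecture for general curves of genus $g$. When $p\equiv1\pmod m$, in particular for $m=2$, we recognize the locus but do not separate its points. The proof of Theorem \ref{thm:key} uses representations whose images may have order divisible by $p$, so it does not apply to the tame fundamental group scheme.
\end{enumerate}
\end{rem}

The paper is organized as follows. In \S\ref{sec:pre}, we collect the facts we need on cusps, Hasse--Witt invariants and vector bundles. In \S\ref{sec:pencil}, we reconstruct pencils. In \S\ref{sec:conf}, we recover the positions of their cuspidal fibres. Theorems \ref{thm:isom} and \ref{thm:hom} are proved in \S\ref{sec:main}.

\section{Preliminaries}\label{sec:pre}

We put $k=\overline{\F}_p$. Base fields are algebraically closed and come with an embedding of $k$. Homomorphisms of profinite groups are continuous. A \textit{covering} of an affine hyperbolic curve $U$ is the smooth compactification $Y$ of a connected tame finite \'etale covering of $U$. Its \textit{cusps} are the points not lying over $U$, and $\Pi_Y\subset\pit(U)$ is the associated open subgroup. Fibre products of curves are always normalized.

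\subsection{Corresponding coverings}

\begin{prop}(cf.\ \cite[Theorem 4.1, \S5]{Ta03}\cite[Theorem 0.4]{Ya}\cite[\S3]{HYZ})\label{prop:inertia}
The tame fundamental group of a hyperbolic curve determines its type. If $U_1,U_2$ are affine hyperbolic curves of the same type, a surjection $\phi\colon\pit(U_1)\twoheadrightarrow\pit(U_2)$ maps the set of inertia subgroups of cusps onto the set of inertia subgroups of cusps. On each of them, identified with $\varprojlim\mu_N(k)$, it is induced by a field automorphism of $k$.
\end{prop}

For a covering $Y_2$ of $U_2$, the \textit{corresponding} covering $Y_1$ of $U_1$ is defined by $\Pi_{Y_1}=\phi^{-1}(\Pi_{Y_2})$. The prime-to-$p$ quotients of these two groups are free of the same rank, so $\phi$ identifies them, together with their subgroups generated by inertia. Hence $Y_1$ and $Y_2$ have the same genus, and $\phi$ induces a bijection between their cusps, compatible with projections and deck transformations. We use it to identify divisors supported on the cusps. Characters of order prime to $p$ are identified too.

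On a covering with at least three cusps, the inertia generators satisfy just one relation in the prime-to-$p$ abelianization, namely that their sum is zero. So the automorphism of $k$ in Proposition \ref{prop:inertia} is the same at all cusps. After changing the embedding of $k$ into the base field of $U_2$, it is the identity. \textit{From now on $\phi$ is a surjection normalized in this way.}

\subsection{Generalized Hasse--Witt invariants}

For a finite dimensional representation $\rho$ of $\Pi_Y$ over $k$, put $h(Y,\rho)=\dim_kH^1(\Pi_Y,\rho)$. This number does not change when cusps are added, because inertia groups have order prime to $p$. As inflation is injective on $H^1$, every representation of $\Pi_{Y_2}$ satisfies
\begin{equation}\label{eq:mono}
h(Y_1,\rho)\ge h(Y_2,\rho).
\end{equation}

Let $p\nmid N$. By Kummer theory, a character $\chi\colon\Pi_Y\to\mu_N$ is represented by a pair $(M,D)$, where $D$ is a divisor supported on the cusps and $M$ is a line bundle with $M^N\simeq\scrO(-D)$. The pair $(M(-D'),D+ND')$ represents the same character, and $D\bmod N$ records the restrictions of $\chi$ to inertia. The \textit{Kummer character} of a function $w$ invertible outside the cusps is $(\scrO,\dv w)$. Let $L(\chi)$ be the line bundle in the representative whose divisor has coefficients in $[0,N)$.

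Write $F$ for the absolute Frobenius. There are natural inclusions $F^*L(\chi)\subset L(\chi^p)$. An unramified representation $\sigma$ has an associated semistable bundle $E$ of degree $0$ with $F^{a*}E\simeq E$ for some $a>0$, and every bundle with this periodicity arises so (cf.\ \cite{LS77}). By Artin--Schreier theory, $h(Y,\chi\otimes\sigma)$ is the \textit{stable rank}, i.e.\ the rank of all sufficiently long composites, of the periodic sequence of Frobenius maps
\begin{equation}\label{eq:chain}
H^1(Y,L(\chi^{p^i})\otimes F^{i*}E)\longrightarrow H^1(Y,L(\chi^{p^{i+1}})\otimes F^{(i+1)*}E).
\end{equation}
Here the sign in Kummer theory is fixed once and for all so that this holds.

We need two special cases. Let $B=F_*\scrO_Y/\scrO_Y$. This is a vector bundle of rank $p-1$ with Euler characteristic $0$. To avoid a clash with characters, we write $\mathrm{eu}(\calG)$ for the Euler characteristic of a coherent sheaf $\calG$.

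\begin{lem}\label{lem:move}
Let $P,Q$ be disjoint reduced divisors of degree $\delta>0$ supported on the cusps, and let $p\nmid e$. Let $\chi=(M_0,e(P-Q))$ be a character with values in $\mu_{e(p+1)}$, and define $M_{i+1}=M_i^p((-1)^i(P-Q))$. For $\sigma$ and $E$ as above, of rank $r$, we have
\[
h(Y,\chi\otimes\sigma)\le r(g(Y)-1+\delta),
\]
with equality if and only if $H^0(B\otimes M_i\otimes F^{i*}E)=0$ for all $i\ge0$.
\end{lem}

\begin{proof}
We have $\chi^{p^i}=(M_i,(-1)^ie(P-Q))$. Put $Q_i=Q$ for even $i$ and $Q_i=P$ for odd $i$. Then $L(\chi^{p^i})=M_i(-Q_i)$ and $L(\chi^{p^{i+1}})=M_i^p(-Q_i)$. So all spaces in (\ref{eq:chain}) have dimension $r(g(Y)-1+\delta)$, and the corresponding $H^0$ vanish. As $Q_i$ is reduced, there is an exact sequence
\[
0\to\scrO(-Q_i)\to F_*\scrO(-Q_i)\to B\to0.
\]
Tensoring it with $M_i\otimes F^{i*}E$ identifies the kernel of (\ref{eq:chain}) with $H^0(B\otimes M_i\otimes F^{i*}E)$.
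\end{proof}

For a power $q=p^a$, let $C_q$ be the $a$-th iterate of the Cartier operator. It satisfies $C_q(f^q\omega)=fC_q(\omega)$ and $\Res(C_q\omega)=(\Res\omega)^{1/q}$.

\begin{lem}\label{lem:line}
Let $w(t)$ be a rational function with a pole at $\infty$, and let $I$ be its set of finite poles. Suppose that all orders of $w$ are less than $q-1$ in absolute value, and let $\chi$ be its Kummer character with values in $\mu_{q-1}$. Then $h(\PP^1,\chi)$ is the stable rank of $z\mapsto(T(w)z)^{1/q}$, where
\[
T(w)=\Bigl(\Res_{t=i}\frac{w\,dt}{t-j}\Bigr)_{i,j\in I}.
\]
\end{lem}

\begin{proof}
We have $L(\chi)=\scrO(-I-\infty)$, and the $q$-th power Frobenius acts by $f\mapsto wf^q$. Its Serre dual is $\omega\mapsto C_q(w\omega)$ on the span of the forms $dt/(t-j)$, $j\in I$. Take residues as coordinates.
\end{proof}

\subsection{Vector bundles}

\begin{lem}(cf.\ \cite{Jo04})\label{lem:gap}
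Let $g(Y)\ge2$ and let $\calN$ be a line bundle of degree $0$. A subsheaf $S\subset B\otimes\calN$ of rank $s$ satisfies $\mathrm{eu}(S)\le-s(p-1-s)(g(Y)-1)/p$.
\end{lem}

\begin{proof}
The bundle $F^*B$ has a decreasing filtration with successive quotients $\Omega,\Omega^2,\dots,\Omega^{p-1}$, and the canonical connection identifies each quotient after the first with the preceding one tensored with $\Omega$. As $F^*S$ is horizontal, its nonzero graded pieces are the first $s$. Hence $p\deg S\le s(s+1)(g(Y)-1)$.
\end{proof}

\begin{lem}\label{lem:generic}
Let $Z$ be a smooth projective curve of genus at least $2$ over $k$, and $\calG$ a semistable bundle with $\mathrm{eu}(\calG)=0$. There is a representation of $\pi_1(Z)$ whose bundle $E\neq0$ satisfies $H^0(\calG\otimes F^{i*}E)=0$ for all $i\ge0$.
\end{lem}

\begin{proof}
Choose $q=p^a$ such that $Z$ and $\calG$ are defined over $\F_q$. By Faltings' criterion \cite[Theorem I.2]{Fa93}, some nonzero bundle $E$, necessarily of degree $0$, makes $\calG\otimes E$ acyclic. This condition therefore defines a dense open subset $W_0$ of the irreducible moduli space of stable bundles of that rank and degree $0$. Frobenius pullback is a dominant rational map on these moduli spaces (cf.\ \cite[Theorem A.6]{Os06}; the case of trivial determinant gives the general one by twisting). So the bundles $E$ with $F^{i*}E\in W_0$ for $0\le i\le a$ form a dense open subset $W$, defined over $\F_q$.

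On $W$ we have $F^{a*}=\Phi\circ V$, where $\Phi$ is the $q$-th power Frobenius of the moduli space and $V$ is a dominant morphism over $\F_q$. Hrushovski's theorem says that an irreducible correspondence dominating both factors meets the graph of $\Phi^n$ for all large $n$ (cf.\ \cite[Theorem 0.1]{Va18}). Hence there is $E\in W(k)$ with $V(E)=\Phi^n(E)$. Then $F^{aj*}E=\Phi^{(n+1)j}(E)$ lies in $W$ for all $j$, and is isomorphic to $E$ for some $j>0$.
\end{proof}

\subsection{Functions of bounded degree}

\begin{lem}\label{lem:cast}
For each $\delta$ there is a constant $b(\delta)$ with the following property. Let a finite group $G$ act on a smooth projective curve $Y$, and let $f$ be a nonconstant function of degree at most $\delta$. Let $Y\to T$ be the map defined by the field generated by the conjugates of $f$. If an element of $G$ acts on $T$ with prime order greater than $b(\delta)$, then $g(T)\le1$.
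\end{lem}

\begin{proof}
The field of $f$ has index at most $\delta$, so at most $\delta$ conjugates generate the field of $T$. Applying the Castelnuovo--Severi inequality successively bounds $g(T)$ in terms of $\delta$. If $g(T)\ge2$, a prime order $\neq p$ of an automorphism of $T$ is at most $2g(T)+1$.
\end{proof}

\section{Reconstruction of pencils}\label{sec:pencil}

\subsection{Semistability of direct images}\label{sec:ss}

Let $Y\to Z$ be a cyclic covering of prime degree $\ell\ge5$, $\ell\ne p$, with $R\ge3$ branch points, and let $\tau$ generate its Galois group. Then $g(Y)\geq 2$ and $g(Y)>g(Z)$. So for any prime $N\equiv1\pmod\ell$ other than $p$, the action of $\tau$ on $H^1(Y,\Z/N)$ has an eigenvector with eigenvalue $\ne1$. This defines an \'etale covering $Y'\to Y$ with group $H\simeq\Z/N$, such that $Y'\to Z$ is Galois with nonabelian group $H\rtimes\langle\tau\rangle$. Put
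\[
\pi\colon Y'\to Z'=Y'/\langle\tau\rangle.
\]
Over each of its fixed points on $Y$, the automorphism $\tau$ has exactly one fixed point on $Y'$. Thus $\pi$ has $R$ branch points, while the genera of $Y'$ and $Z'$ tend to infinity with $N$.

\begin{lem}\label{lem:gon}
The gonality of $Y'$ tends to infinity with $N$.
\end{lem}

\begin{proof}
Suppose that $Y'$ has a function of degree at most $\delta$ and that $N>\max(\delta,b(\delta))$. Form $T$ as in Lemma \ref{lem:cast} for $G=H\rtimes\langle\tau\rangle$. The fibres of $Y'\to T$ have fewer than $N$ points, so $H$ acts freely on $T$. Hence $T$ has genus $1$ and $H$ acts by translations. Then $\tau$ induces an automorphism of order $\ell$ of the Jacobian of $T$. But the automorphism group of an elliptic curve has order dividing $24$.
\end{proof}

\begin{lem}\label{lem:ss}
For all sufficiently large $N$ the following holds. Let $\calN$ be a line bundle of degree $0$ on $Y'$, and put $\calN_j=\tau^{j*}\calN$ for $j\in\Z/\ell$. Suppose that for $i\ne j$ the bundle $\calN_j\otimes\calN_i^{-1}$ is nontrivial and is pulled back from $Y$. Then $\pi_*(B\otimes\calN)$ is semistable.
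\end{lem}

\begin{proof}
Put $c=p\ell^2R$. Take $N>c$ so large that $g(Y')-1>2cp$ and the gonality of $Y'$ exceeds $2cp$. By Lemma \ref{lem:gap}, every subsheaf of $B\otimes\calN_j$ has Euler characteristic $\le0$, and even $<-2c$ unless its rank is $0$ or $p-1$. Considering kernel and image, we deduce:
\begin{itemize}
\item[$(*)$] A nonzero map to $B\otimes\calN_j$ from a subsheaf of colength at most $2c$ in $B\otimes\calN_i$ is injective, and its image has the same colength.
\end{itemize}

Suppose that $S\subset\pi_*(B\otimes\calN)$ has $\mathrm{eu}(S)>0$. Its rank $s$ is less than $\ell(p-1)$. The sheaf $\pi^*S$ embeds in $\bigoplus_jB\otimes\calN_j$, with nonzero projection to each summand, and
\[
\mathrm{eu}(\pi^*S)=\ell\,\mathrm{eu}(S)-s(\ell-1)R/2\ge-c.
\]
Filter $\pi^*S$ by the kernels of the successive projections. Each graded piece is a subsheaf of one summand, of Euler characteristic $\ge-c$, hence of rank $0$ or $p-1$. So for a proper subset $J\subset\Z/\ell$, the projection embeds $\pi^*S$ in $\bigoplus_{i\in J}B\otimes\calN_i$ with colength at most $c$. Take $j\notin J$, and restrict the $j$-th projection to the intersections of $\pi^*S$ with these summands. For some $i\in J$ we get a nonzero rational map
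\[
\theta\colon B\otimes\calN_i\dashrightarrow B\otimes\calN_j
\]
which is regular on a subsheaf of colength at most $c$. By $(*)$, it has an inverse with the same property.

View $\theta$ as a rational section of the $H$-equivariant bundle $\mathcal{E}nd(B)\otimes\calN_j\otimes\calN_i^{-1}$. For $\kappa\in H$, the endomorphism $\theta^{-1}\kappa^*\theta$ is regular on a subsheaf of colength at most $2c$. The coefficients of its characteristic polynomial have at most $2cp$ poles, counted with multiplicity, so they are constant. Subtracting an eigenvalue and using $(*)$, we see that $\kappa^*\theta$ is a constant multiple of $\theta$. So the sets of poles of $\theta$ and of $\theta^{-1}$ are $H$-stable. They have at most $c<N$ points, and are therefore empty.

Thus $\theta$ is an isomorphism. Its determinant gives $\calN_i^{p-1}\simeq\calN_j^{p-1}$. The first steps of the Harder--Narasimhan filtrations of the Frobenius pullbacks give $\Omega^{p-1}\otimes\calN_i^p\simeq\Omega^{p-1}\otimes\calN_j^p$. Hence $\calN_i\simeq\calN_j$, a contradiction.
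\end{proof}

\subsection{Linear equivalence of cuspidal divisors}

Call a prime $\ell\ge5$ \textit{suitable} if $-1$ is a power of $p$ modulo $\ell$. There are infinitely many, since the numbers $p^{2^j}+1$ have no common odd prime factors and are not divisible by $4$ for $j\geq 1$.

\begin{prop}\label{prop:class}
Let $Y_i\to Z_i$ ($i=1,2$) be corresponding maps of coverings, cyclic of suitable prime degree $\ell$ and with $R>0$ branch points. Assume that $R\ge3$ or $g(Z_i)\ge1$. Let $P,Q$ be nonzero disjoint reduced divisors supported on the cusps of $Y_i$, and let $p\nmid e$. If $e(P-Q)$ is principal on $Y_1$, then its class on $Y_2$ is invariant under $\mathrm{Gal}(Y_2/Z_2)$.
\end{prop}

\begin{proof}
Suppose that the class is not invariant. This is an open condition in families. So, after spreading out $Y_2\to Z_2$ and composing $\Pi_{Z_1}\to\Pi_{Z_2}$ with a specialization map (cf.\ \cite[Expos\'e XIII, 2.10]{Gr71}), we may assume that $Z_2$ is a curve over $k$. All line bundles of degree $0$ on $Y_2$ are then torsion. In particular, a given nontrivial one stays nontrivial on any covering of sufficiently large prime degree. If $R<3$, pulling back along an \'etale cyclic covering of $Z_i$ of such a degree reduces us to $R\ge3$.

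Let $\chi$ be the character $(\scrO,e(P-Q))$ of $\Pi_{Y_1}$ with values in $\mu_{e(p+1)}$. On $Y_2$ it is represented by some $(M_0,e(P-Q))$. The sequence $(M_j)$ of Lemma \ref{lem:move} is periodic, and $M_j^{e(p+1)}\simeq\scrO(\pm e(P-Q))$. So no $M_j$ is invariant. As $\ell$ is prime, the conjugates of each $M_j$ are pairwise distinct. Form corresponding coverings $\pi\colon Y_i'\to Z_i'$ as in \S\ref{sec:ss}, with $N$ so large that $g(Z_i')\ge2$, that Lemma \ref{lem:ss} applies, and that these conjugates remain distinct on $Y_2'$.

Choose a character $\lambda$ of $\Pi_{Z_i'}$ of order $\ell$, ramified at exactly three points, all of them branch points of $\pi$. Then $\deg L(\lambda)+\deg L(\lambda^{-1})=-3$. Since $\ell$ is suitable, we may replace $\lambda$ by some $\lambda^{p^j}$ and assume that
\begin{equation}\label{eq:unequal}
\deg L(\lambda)\ne\deg L(\lambda^p).
\end{equation}
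The restriction of $\lambda$ to $Y_i'$ is unramified, and defines a $\tau$-equivariant line bundle $\Lambda$ of degree $0$.

On $Z_2'$, the finitely many bundles $\pi_*(B\otimes M_j\otimes\Lambda^{p^j})$ are semistable by Lemma \ref{lem:ss}, and have Euler characteristic $0$. Apply Lemma \ref{lem:generic} to their direct sum. We get an unramified representation $\sigma$ of $\Pi_{Z_2'}$ for which $h(Y_2',\chi\otimes\lambda\otimes\sigma)$ attains the bound of Lemma \ref{lem:move}.

Now let $E$ be the bundle of $\sigma$ on $Z_1'$. The Frobenius map
\[
H^1(Y_1',\Lambda\otimes\pi^*E)\to H^1(Y_1',\Lambda^p\otimes\pi^*F^*E)
\]
commutes with $\tau$. The spaces of invariants are $H^1(Z_1',L(\lambda)\otimes E)$ and $H^1(Z_1',L(\lambda^p)\otimes F^*E)$. Their dimensions differ, by (\ref{eq:unequal}) and Riemann--Roch. So the map is not bijective, and $B\otimes\Lambda\otimes\pi^*E$ is not acyclic. Having Euler characteristic $0$, this bundle has a nonzero section. On $Y_1'$ the line bundle $M_0$ of $\chi$ is trivial, so $h(Y_1',\chi\otimes\lambda\otimes\sigma)$ is strictly less than the same bound. This contradicts (\ref{eq:mono}).
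\end{proof}

\subsection{Cuspidal pencils}

\begin{definition}
A \textit{cuspidal pencil} on a covering $V$ is a finite morphism $u\colon V\to\PP^1$ with a set $\Sigma\subset\PP^1$ of at least three points, such that $u^{-1}(\Sigma)$ consists of cusps and one of the following holds.
\begin{enumerate}
\item[(a)] The map $u$ is \'etale over $\Sigma$.
\item[(b)] We have $g(V)>0$, the degree of $u$ is a prime $\ne p$, and $u$ is totally ramified over $\Sigma$.
\end{enumerate}
Its \textit{multiplicity} $e$ is $1$ in case (a) and $\deg u$ in case (b).
\end{definition}

\begin{thm}\label{thm:pencil}
Let $V_1,V_2$ be corresponding coverings and $(u,\Sigma)$ a cuspidal pencil on $V_1$. There are a cuspidal pencil $(u',\Sigma')$ on $V_2$ and a bijection $\Sigma\to\Sigma'$, $s\mapsto s'$, such that $u^*(s)=u'^*(s')$ for all $s\in\Sigma$.
\end{thm}

\begin{proof}
Two fibres determine a map to $\PP^1$ up to an automorphism of $\PP^1$. So we may assume that $\Sigma=\{0,1,\infty\}$. Put $\delta=\deg u$ and $D_s=u^*(s)$. The case $\delta=1$ is trivial, so let $\delta\geq 2$.

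Take a suitable prime $\ell>\max(2\delta,b(\delta))$, and let $Y_1\to V_1$ be the covering $t^\ell=u$. For $\zeta\in\mu_\ell\cup\{\infty\}$, the fibre $G_\zeta=t^*(\zeta)$ has degree $\delta$ and is $e$ times a reduced divisor of cusps. Proposition \ref{prop:class} applies to $\dv(t-1)=G_1-G_\infty$. As $G_\infty$ is Galois invariant, $G_1-G_\zeta$ is the divisor of a function on $Y_2$ for $\zeta\in\mu_\ell\setminus\{1\}$.

Form $Y_2\to T$ from one such function as in Lemma \ref{lem:cast}, and let $\delta'$ be its degree. Then $G_1$ is the pullback of a divisor on $T$, so $\delta'\mid\delta$. The group $\mu_\ell$ acts faithfully on $T$, with a fixed point, and $g(T)\le1$. Since $\ell\ge5$, we get $T\simeq\PP^1$. Choose a coordinate $t'$ on $T$ which is an eigenvector. Then $v=t'^\ell$ is a function of degree $\delta'$ on $V_2$, and $Y_2$ is obtained by extracting its $\ell$-th root.

Comparing inertia gives $\dv v\equiv c(D_0-D_\infty)\pmod\ell$ for some integer $c$. The orders of $v$ are less than $\ell/2$ in absolute value, so
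\[
\dv v=\pm\frac{\delta'}{\delta}(D_0-D_\infty).
\]
In case (a), integrality gives $\delta'=\delta$. In case (b), the same holds because $\delta$ is prime and $g(V_2)>0$. So $D_0$ and $D_\infty$ are fibres of $v$. Moreover $G_1$ is a single fibre of $t'$, and hence $D_1$ is a fibre of $v$.
\end{proof}

We call $(u',\Sigma')$ the \textit{counterpart} of $(u,\Sigma)$.

\begin{cor}\label{cor:kummer}
Let $N$ be prime to $pe$.
\begin{enumerate}
\item Choose coordinates such that $0,1,\infty\in\Sigma$ correspond to $0,1,\infty\in\Sigma'$. Then the coverings $t^N=u$ and $t'^N=u'$ correspond. The map $t$, with the preimage of $\Sigma$, is a cuspidal pencil of multiplicity $e$. For a suitable choice of the root $t'$, its counterpart is $t'$, and each $\zeta\in\mu_N$ corresponds to itself.
\item Let $w,w'$ be rational functions on $\PP^1$ with corresponding divisors supported on $\Sigma,\Sigma'$. Then $w\circ u$ and $w'\circ u'$ have the same Kummer character with values in $\mu_N$.
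\end{enumerate}
\end{cor}

\begin{proof}
The covering $t^N=u$ is totally ramified over the zeros and poles of $u$, and $t$ is a cuspidal pencil of multiplicity $e$. Let $t'$ be its counterpart, normalized to have the same fibres over $0,1,\infty$. Then $t'^N$ and $u'$ have the same divisor and agree where $t'=1$, so they are equal. The Kummer characters of $u$ and $u'$ factor through the same cyclic group, and agree on an inertia subgroup mapping onto it. So they coincide. This proves (1). Assertion (2) follows, since $w$ is a product of functions of degree one with zero and pole in $\Sigma$.
\end{proof}

\section{The positions of the cuspidal fibres}\label{sec:conf}

\subsection{Linear maps as residues}

\begin{lem}\label{lem:program}
Let $n>1$ be prime to $p$, let $c$ generate $\mu_n$, and put $\F=\F_p(\mu_n)$. Let $A,I$ be disjoint subsets of $\mu_n\setminus\{1,c\}$, let $Z$ be an $I\times A$ matrix over $\F$, and let $b\ge1$. There is $\gamma\in\F(t)$ with the following properties.
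\begin{enumerate}
\item Its order is $<-b$ on $I\cup\{\infty\}$, is $>b$ on $(\mu_n\setminus I)\cup\{0\}$, and is $0$ elsewhere.
\item Let $\eta$ be a rational differential over an extension of $k$, whose finite poles are simple and lie in $A$, and whose pole at $\infty$ has order at most $b$. Then $(\Res_i\gamma\eta)_{i\in I}=Z(\Res_a\eta)_{a\in A}$.
\end{enumerate}
\end{lem}

\begin{proof}
A function $\beta\in\F(t)$ whose finite poles lie in $\mu_n$ acts on vectors $z=(z_x)_{x\in\mu_n}$ by
\[
z\longmapsto\Bigl(\Res_{a}\,\beta\sum_x\frac{z_x\,dt}{t-x}\Bigr)_{a\in\mu_n}.
\]
Put $\nu=\#\F-1$. The function $t^j$, for $j\geq 0$, multiplies each $z_x$ by $x^j$. The function $(t-a)^\nu$ replaces $z_a$ by $0$. By the residue theorem, $(t-a)^{-\nu}$ replaces $z_a$ by $-\sum_{x\ne a}z_x$. The last two leave all other coordinates unchanged. So for $a\ne a'$ and $0\le j<n$, the successive action of
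\[
t^j,\quad(t-a')^{-\nu},\quad t^{n-j},\quad(t-a)^\nu
\]
replaces $z_{a'}$ by $-\sum_{x\ne a'}(x/a')^jz_x$, then replaces $z_a$ by $0$, and changes nothing else. Call this the \textit{transfer} from $a$ to $a'$ with exponent $j$.

Let $J\subset\mu_n\setminus\{1,c\}$. Consider vectors supported on $J\cup\{c\}$ with $z_c=\alpha(z|_J)$, where $\alpha$ is a linear form over $\F$. Put $v_j=\sum_{x\in J}x^jz_x$. The transfer from $c$ to $1$ with exponent $j$, followed by the transfer from $1$ to $c$ with exponent $0$, replaces $\alpha$ by
\[
\psi_j(\alpha)=c^j\alpha+v_j-v_0.
\]
The $\psi_j$ generate, as a semigroup, a finite group of affine transformations. Its subgroup of translations is stable under multiplication by $c$, so it is an $\F$-vector space. It contains $\psi_j\psi_1^{-j}$, which is the translation by
\[
v_j-v_0-\frac{c^j-1}{c-1}(v_1-v_0).
\]
If $z\in\F^J$ is killed by all these forms, then $j\mapsto\sum_{x\in J}z_xx^j$ is a combination of $j\mapsto1$ and $j\mapsto c^j$. Independence of characters gives $z=0$. So all translations occur, and from $\alpha=0$ we can reach every $\alpha$. A further transfer from $c$ to a point $i\notin J\cup\{1,c\}$ then places any prescribed linear form of $z|_J$ in the coordinate $i$.

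Do this for the points of $I$ one after another, with $J$ the union of $A$ and the points already treated. Finish with the function $t^\nu\prod_{a\in\mu_n\setminus I}(t-a)^\nu$. We obtain a sequence $\beta_1,\dots,\beta_r$ whose successive action sends each vector $z$ supported on $A$ to $Zz$. At a point of $I\cup\{\infty\}$, the last $\beta_j$ of nonzero order has a pole. At a point of $(\mu_n\setminus I)\cup\{0\}$, it has a zero.

Let $q$ be a large power of $\#\F$, and put $\gamma=\prod_j\beta_j^{q^j}$. Then (1) holds. The operator $C_q$ sends a form $\omega$ whose poles have order at most $q$ to $\sum_{a\neq\infty}(\Res_a\omega)^{1/q}dt/(t-a)$. Taking residues in
\[
C_q^{r+1}(\gamma\eta)=C_q\bigl(\beta_rC_q(\cdots\beta_1C_q(\eta)\cdots)\bigr)
\]
gives (2), because the matrices of the $\beta_j$ are fixed by the $q$-th power map.
\end{proof}

\subsection{A congruence and its application}

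\begin{thm}\label{thm:conf}
Suppose that $\phi$ is an isomorphism. Let $(u,\Sigma)$ be a cuspidal pencil on a covering $V_1$, with counterpart $(u',\Sigma')$. Assume that $u$ and $u'$ are both cyclic of prime degree $m$, where $p\not\equiv0,1\pmod m$. Choose coordinates in which corresponding points are listed as
\[
\Sigma=\{0,1,\infty,x_1,\dots,x_r\},\qquad\Sigma'=\{0,1,\infty,x_1',\dots,x_r'\}.
\]
Then there is a $k$-isomorphism $k(x_1,\dots,x_r)\simeq k(x_1',\dots,x_r')$ sending $x_i$ to $x_i'$.
\end{thm}

\begin{proof}
\textit{Step 1: the congruence.} Let $q$ be a power of $p$ whose order $o$ modulo $m$ is greater than $1$. Let $w,w'$ have corresponding divisors on $\Sigma,\Sigma'$, and let $\chi,\chi'$ be their Kummer characters with values in $\mu_{q-1}$. By Corollary \ref{cor:kummer}(2), we have $h(V_1,u^*\chi)=h(V_2,u'^*\chi')$. By Shapiro's lemma,
\[
h(V_1,u^*\chi)=\sum_\epsilon h(\PP^1,\chi\epsilon),
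\]
where $\epsilon$ runs over the characters of the Galois group of $u$. Applying the $q$-th power map to the coefficients gives $h(\PP^1,\chi\epsilon)=h(\PP^1,\chi\epsilon^q)$. The nontrivial $\epsilon$ fall into orbits of length $o$. The same holds for $u'$, so
\begin{equation}\label{eq:cong}
h(\PP^1,\chi)\equiv h(\PP^1,\chi')\pmod o.
\end{equation}
By Corollary \ref{cor:kummer}(1), this remains valid after a Kummer covering of $\PP^1$ of degree prime to $pm$, branched at $0$ and $\infty$.

\textit{Step 2: matrices of linear forms.} Choose a large $N_0$ prime to $pm$, and pass to the covering $s^{N_0}=u$. Choose a root $y_i$ of $y_i^{N_0}=x_i$, and let $y_i'$ be the corresponding point. Put
\[
G(s)=\prod_i(s-y_i)^i,\qquad G'(s)=\prod_i(s-y_i')^i.
\]
Choose $A\subset\mu_{N_0}$ with $\deg G+1$ elements and $a_*\in\mu_{N_0}\setminus A$, such that $A\cup\{a_*\}$ omits $1$ and some generator of $\mu_{N_0}$. Neither $G$ nor $G'$ vanishes on $\mu_{N_0}$.

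Now pass to a second covering $t^N=s$, with $N$ prime to $pm$, and put $\F=\F_p(\mu_{N_0N})$. Let $I$ be the fibre over $a_*$. Together with the preimage of $A$, it omits $1$ and a generator of $\mu_{N_0N}$. Put
\[
w_0=G(s)\,\frac{s-a_*}{\prod_{a\in A}(s-a)}.
\]
A form $\omega=\sum_{j\in I}z_jdt/(t-j)$ equals $P(t)dt/(t^N-a_*)$ with $\deg P<N$. So the vector of residues of $w_0\omega$ on the fibre over $a\in A$ is $G(a)D_az$, where $D_a\in\mathrm{GL}_N(\F)$ does not depend on $G$. Given any $N\times N$ matrices $M_a$ over $\F$, apply Lemma \ref{lem:program} to the matrix with blocks $M_aD_a^{-1}$ and a large $b$. The function $w=\gamma w_0$ has a pole at $\infty$, its set of finite poles is $I$, and
\begin{equation}\label{eq:pencil}
T(w)=\sum_{a\in A}G(a)M_a.
\end{equation}
Replacing $G$ by $G'$ gives a function $w'$ with the corresponding divisor, and $T(w')=\sum G'(a)M_a$.

\textit{Step 3: polynomial relations.} Fix $a_0\in A$, and put $\xi_a=G(a)/G(a_0)$ and $\xi_a'=G'(a)/G'(a_0)$. Suppose that a polynomial $\Psi$ over $k$ has $\Psi(\xi)=0$ and $\Psi(\xi')\ne0$. By Higman's linearization \cite{Hi40}, elementary row and column operations turn some $\mathrm{diag}(\Psi,1,\dots,1)$ into a matrix whose entries have degree at most one. This matrix has corank $1$ at $\xi$ and is invertible at $\xi'$. Choose $N$ prime to $pm$, larger than its size, and such that $\F$ contains its coefficients. For instance, take a large prime modulo which the order of $p$ is sufficiently divisible. Adding an identity block and using (\ref{eq:pencil}), we get $w,w'$ such that $T=T(w)$ has corank $1$ and $T'=T(w')$ is invertible.

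In the same way we realize $ST$ and $ST'$ for each of the finitely many $S\in\mathrm{GL}_N(\F_p)$. Choose $q\not\equiv1\pmod m$ so large that Lemma \ref{lem:line} applies to all the functions involved. Let the column $v$ and the row $\alpha$ span the right and left kernels of $T$. The map $z\mapsto(STz)^{1/q}$ has stable rank $N-1$ if its image does not contain its kernel, that is, if
\[
\alpha S^{-1}v^{(q)}\ne0,
\]
where $v^{(q)}$ is the vector of $q$-th powers. Some $S$ satisfies this, because $\mathrm{GL}_N(\F_p)$ spans the matrix algebra. For this $S$, Lemma \ref{lem:line} shows that the two sides of (\ref{eq:cong}) are $N-1$ and $N$. This is a contradiction.

By symmetry, $\xi$ and $\xi'$ satisfy the same polynomial relations over $k$. The resulting isomorphism $k(\xi)\simeq k(\xi')$ takes the monic polynomial $G$ to $G'$, by interpolation. An extension to algebraic closures takes $y_i$ to $y_i'$, since the multiplicities are distinct. It therefore takes $x_i$ to $x_i'$.
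\end{proof}

\section{Superelliptic curves}\label{sec:main}

Let $U_1$ be the curve $y^m=\prod_{i=1}^d(x-a_i)$, with $m,d,g$ as in the introduction, and let $U_2$ have type $(g,1)$. Let $X,X'$ be their compactifications, and denote both cusps by $\infty$. We fix a normalized surjection $\phi\colon\pit(U_1)\twoheadrightarrow\pit(U_2)$.

\subsection{Towers}

Start with $u_0=x\colon V_0=X\to T_0=\PP^1$. Given a cyclic map $u_j\colon V_j\to T_j\simeq\PP^1$ of degree $m$, choose two of its branch points, called the \textit{centres}. Let $T_{j+1}\to T_j$ be the cyclic covering of degree $m$ branched exactly at the centres, and let $u_{j+1}\colon V_{j+1}\to T_{j+1}$ be the pullback of $u_j$. As $d\ge5$, each $u_j$ has at least five branch points not lying over $\infty$. So $V_{j+1}$ is connected, and it is \'etale over $V_j$ by Abhyankar's lemma.

A \textit{tower} is a finite sequence of such steps in which no centre lies over $\infty$, except possibly in the first step. Let $V_j'$ be the covering of $X'$ corresponding to $V_j$.

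\begin{lem}\label{lem:tower}
For every tower there are maps $u_j'\colon V_j'\to T_j'\simeq\PP^1$ of degree $m$ such that:
\begin{enumerate}
\item the fibres of $u_j$ consisting of cusps are also fibres of $u_j'$;
\item $\mathrm{Gal}(V_{j+1}'/V_j')$ acts faithfully on $T_{j+1}'$, and $u_j'$ is the quotient of $u_{j+1}'$ by this group.
\end{enumerate}
\end{lem}

\begin{proof}
Add two steps to the tower. At the top, the points over $\infty$ are at least four in number and define a cuspidal pencil. It is of kind (a) if $\infty$ was a centre, and of kind (b) otherwise. Theorem \ref{thm:pencil} gives the map $u'_j$ at the top.

Suppose that $u_{j+1}'$ has been constructed. We have $g(V_{j+1}')\ge m(g-1)+1>(m-1)^2$. As $m$ is prime, the Castelnuovo--Severi inequality shows that $V_{j+1}'$ has only one pencil of degree $m$ without base points. So the Galois group acts on $T_{j+1}'$. The action is nontrivial, since $V_j'$ is not rational. Define $u_j'$ as the quotient. Its fibres are the images of those of $u_{j+1}'$. Each cuspidal fibre of $u_j$ consists of $1$ or $m$ points, so (1) follows.
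\end{proof}

By (2), the covering $V_{j+1}'\to V_j'$ is the pullback of $T_{j+1}'\to T_j'$. As it is \'etale, both branch points of $T_{j+1}'\to T_j'$ are branch points of $u_j'$.

\subsection{Proof of Theorem \ref{thm:hom}}\label{sec:recog}

Every tower gives a function $u_0'$ on $X'$ with polar divisor $m\infty$. There is no nonconstant function with a smaller polar divisor. Indeed, its degree would be prime to $m$, and we would have $g\le(m-1)(m-2)/2$, contrary to $d>m$. So all towers give the same function $x'$, up to an affine transformation.

Let $\epsilon_i\in H^1(X,\mu_m)=H^1(X',\mu_m)$ be the Kummer character of $x-a_i$. By Kummer theory, the only linear relation among these is $\sum\epsilon_i=0$. In particular any four of them are independent.

Consider the one-step tower with centres $a_i,\infty$. The $m$ cusps of $V_1'$ form one fibre of $u_1'$. So $T_1'\to T_0'$ is branched at $\infty$ and at one other point $a_i'$. The Kummer character $\epsilon_i'$ of $x'-a_i'$ therefore satisfies $\epsilon_i=c_i\epsilon_i'$ with $c_i\in\F_m^\times$. It follows that the $a_i'$ are distinct and that $\sum c_i\epsilon_i'=0$. Since $x'$ has degree $m$, the curve $X'$ has an equation
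\[
y^m=\prod_i(x'-a_i')^{c_i}.
\]

Next consider the one-step tower with centres $a_i,a_j$. The $m$ cusps of $V_1'$ now lie in different fibres of $u_1'$. So $T_1'\to T_0'$ is branched at two finite branch points $a_r',a_s'$ of $x'$. Hence $\epsilon_i-\epsilon_j$ is proportional to
\[
\epsilon_r'-\epsilon_s'=c_r^{-1}\epsilon_r-c_s^{-1}\epsilon_s.
\]
By independence, $\{r,s\}=\{i,j\}$ and $c_i=c_j$. Thus all exponents are equal, and $U_2$ is the curve $y^m=\prod(x'-a_i')$.

Every $(m,d)$-superelliptic curve is a specialization of the generic one. Conversely, every specialization gives a surjection of tame fundamental groups (cf.\ \cite[Expos\'e XIII, 2.10]{Gr71}). This proves the last assertion. \qed

\subsection{Proof of Theorem \ref{thm:isom}}\label{sec:end}

The tame fundamental group is unchanged by extension of the algebraically closed base field, so it depends only on the point of the moduli space. Conversely, let $\phi$ be an isomorphism. By Proposition \ref{prop:inertia} and \S\ref{sec:recog}, the curve $U_2$ is given by $y^m=\prod(x'-a_i')$. In every tower the maps $u_j'$ are pullbacks of $x'$, so they are cyclic.

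Choose a tower of length $n$ in which $\infty$ is not a centre and each $a_i$ is the image of some centre. Let $\Sigma_j\subset T_j$ and $\Sigma_j'\subset T_j'$ be the preimages of $\infty$. Both are identified with the set of cusps of $V_j$, compatibly with projections and deck transformations. The hypothesis on $p$ forces $m\ge3$, so these sets have at least three points for $j\ge1$.

Apply Theorem \ref{thm:conf} to the cuspidal pencil $(u_n,\Sigma_n)$. After embedding $K_1$ and $K_2$ suitably over $k$ in one algebraically closed field, we get an isomorphism $T_n\simeq T_n'$ inducing the given bijection $\Sigma_n\simeq\Sigma_n'$. It commutes with the deck transformations of the last step, since it does so on at least three points. So it descends to $T_{n-1}\simeq T_{n-1}'$, again compatibly with the cusps. Continuing, we get compatible isomorphisms $T_j\simeq T_j'$ for all $j\ge0$.

These isomorphisms take the centres to branch points of the maps $u_j'$, and these lie over branch points of $x'$. So $T_0\simeq T_0'$ fixes $\infty$ and maps $\{a_1,\dots,a_d\}$ into, hence onto, $\{a_1',\dots,a_d'\}$. Thus $U_1$ and $U_2$ become isomorphic over the common field, and define the same point of $M_{g,1,\F_p}$. \qed

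\end{document}
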